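\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Power saving limit multiplicities for higher rank lattices}
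\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple Lie group of real rank at least two. We prove that the multiplicity of a non-tempered representation in $L^2(\Gamma\backslash G)$ is bounded by a power less than one of the covolume, uniformly over all cocompact lattices $\Gamma<G$. No congruence condition is imposed and the lattices need not be commensurable. We deduce a power saving for Betti numbers of higher rank locally symmetric spaces. The proof combines the Nevo-Zimmer theorem with a mass transport argument for returns of horospheres.
\end{abstract}

\maketitle

\section{Introduction and statements of the main results}

Let $G$ be a connected simple Lie group with finite center and $\Gamma<G$ a cocompact lattice. The representation of $G$ on $L^2(\Gamma\backslash G)$ is a direct sum of irreducible ones, and we write $m(\pi,\Gamma)$ for the multiplicity of $\pi$. By the trace formula, these multiplicities are governed by the stabilizers $\Gamma_z<G$ of the points $z\in\Gamma\backslash G$. If $\Gamma$ has finite index in a fixed lattice $\Gamma_1$, the stabilizers are recorded by a character of $\Gamma_1$, namely the proportion $\chi_\Gamma(\gamma)$ of points of $\Gamma\backslash\Gamma_1$ fixed by $\gamma$.

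In higher rank, invariant random subgroups and characters are rigid \cite{SZ94,Bek07,Pe14}. Boutonnet-Houdayer \cite{BH21} and Bader-Boutonnet-Houdayer-Peterson \cite{BBHP22} derived character rigidity from boundary theory; see \cite{DGGHL25,MY26} for recent work without property (T). A main application of this circle of ideas is the limit multiplicity theorem of \cite{7s17}. It implies that $m(\pi,\Gamma)=o(\vol(\Gamma\backslash G))$ for non-tempered $\pi$, along every uniformly discrete sequence of cocompact lattices with covolume tending to infinity. The proof is by compactness and gives no rate. The expected rate is expressed by the following invariant.

\begin{defn}
For an irreducible unitary representation $\pi$ of $G$, let $p(\pi)\in[2,\infty]$ be the infimum of the $p\geq2$ such that the $K$-finite matrix coefficients of $\pi$ lie in $L^p(G)$, where $K$ is a maximal compact subgroup. Thus $\pi$ is tempered exactly when $p(\pi)=2$.
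\end{defn}

For congruence subgroups, Sarnak-Xue \cite{SX91} conjectured the bound $\vol(\Gamma\backslash G)^{2/p(\pi)+\eps}$. Golubev-Kamber \cite{GK23} introduced the \emph{density hypothesis with parameter $\alpha$}, in which $2/p$ is replaced by $1-\alpha(1-2/p)$. Power savings are known for congruence subgroups of a fixed lattice \cite{7s17,FL18,GK23}, where they come from reduction modulo primes. For arithmetic approaches to varying commensurability classes, see \cite{FHMM24,FHR26}. We obtain a power saving for all cocompact lattices at once.

\begin{letterthm}\label{thm:A}
Let $G$ be a connected simple Lie group with finite center and real rank at least $2$. There is $\alpha>0$ with the following property. Let $p>2$ and let $\cK$ be a compact subset of the unitary dual of $G$ on which $p(\pi)>p$. Then there is a constant $C$ such that
\[
\sum_{\pi\in\cK}m(\pi,\Gamma)\leq C\,\vol(\Gamma\backslash G)^{1-\alpha(1-2/p)}
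\]
for every cocompact lattice $\Gamma<G$.
\end{letterthm}

Theorem \ref{thm:A} is proved in \S\ref{ss:mult}. It fails in rank one: a closed hyperbolic manifold whose fundamental group surjects onto a non-abelian free group has covers with first Betti number proportional to the volume.

Write $X=G/K$ and $\delta(G)=\operatorname{rank}_\C G-\operatorname{rank}_\C K$.

\begin{letterthm}\label{thm:B}
For $G$ as in Theorem \ref{thm:A}, there are $\kappa>0$ and $C$ such that every closed manifold $\mathcal M=\Gamma\backslash X$, with $\Gamma<G$ torsion-free, satisfies
\[
b_i(\mathcal M)\leq C\vol(\mathcal M)^{1-\kappa}\qquad\text{whenever}\quad |2i-\dim X|>\delta(G).
\]
If $\delta(G)=0$, the middle Betti number is $|\chi(\mathcal M)|+O(\vol(\mathcal M)^{1-\kappa})$.
\end{letterthm}

Theorem \ref{thm:B} is proved in \S\ref{ss:mult}. Both results come from an estimate on stabilizers. Let $|g|$ be the distance by which $g$ moves the base point of $X$, and let $\Xi$ be the Harish-Chandra function.

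\begin{letterthm}\label{thm:C}
For $G$ as in Theorem \ref{thm:A}, there is $\alpha_0>0$ such that for every $\eps>0$ and every cocompact lattice $\Gamma<G$ of covolume $V$,
\[
\frac1V\int_{\Gamma\backslash G}\ \sum_{\gamma\in\Gamma_z,\ |\gamma|\leq\alpha_0\log V}\Xi(\gamma)\dd z\ \leq\ C_\eps V^\eps .
\]
\end{letterthm}

Theorem \ref{thm:C} is proved in \S\ref{ss:count}. The identity element alone contributes $1$ to the left side. For subgroups $\Gamma$ of index $n$ in a fixed cocompact lattice $\Gamma_1$, the theorem gives, after decreasing $\alpha_0$,
\[
\sum_{\gamma\in\Gamma_1,\ |\gamma|\leq\alpha_0\log n}\chi_\Gamma(\gamma)\,\Xi(\gamma)\leq C_\eps n^\eps .
\]
This is the weak injective radius property of \cite{GK23} with a positive parameter, for all finite index subgroups.

Let us describe the proof. We count how often a large piece of the horosphere through $z$ returns close to $z$. Non-tempered spectrum makes the \emph{mean} number of returns large. Boundary theory only sees \emph{typical} points, and the mean could be carried by a set of very small measure.

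In \S\ref{sec:returns} we show that this cannot happen: if the mean is large, then most points have many returns along a longer piece of horosphere. In \cite{BBHP22}, one passes to a factor of a product group. Our group is simple, and we use instead a rank one subgroup $H$ that commutes with the horospherical dilation. Moving by an element of $H$ with volume expansion $D$ divides the number of returns by at most about $D$. On the other hand $H$ acts on $L^2_0(\Gamma\backslash G)$ by a tempered representation, so the move enlarges small sets by about $D$. The two factors cancel.

In \S\ref{sec:typical} we show that if most points have many returns at scale $t$, then the covolume is at most $e^{Ct}$. The returns can be used to perturb the past of a trajectory in the direction of each simple root. This is incompatible with the projective factor given by the theorem of Nevo-Zimmer \cite{NZ02}.

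The temperedness of small subgroups is an idea of Howe \cite{Ho82}, developed by Oh \cite{Oh02}. Applying the Nevo-Zimmer theorem to limits of averaged measures is the method of \cite{FG23}, and a quantitative version appears in \cite{GMSY26}. The passage between counting and multiplicities follows \cite{SX91,GK23}; see \cite{Lu26} for the equivalence of counting and spherical density.

\begin{rem}
We do not reach the Sarnak-Xue exponent $\alpha=1$, because both steps lengthen the horosphere by a constant factor. The constants $C$ and $C_\eps$ are ineffective. Arithmeticity enters only through the standard Lemma \ref{lem:sep}, and the congruence subgroup property is not used.
\end{rem}

\section{Preliminaries}

We fix notation in \S\ref{ss:not} and study stabilizers in \S\ref{ss:stab}. The facts we need from representation theory and boundary theory are in \S\ref{ss:rep} and \S\ref{ss:NZ}.

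\subsection{Notation}\label{ss:not}

Throughout, $G$ is as in Theorem \ref{thm:A} and $r\geq2$ is its real rank. Constants $c,C>0$ depend only on $G$ and on fixed choices, and may change from line to line.

Let $G=KAN$ be an Iwasawa decomposition, $P=MAN$ the minimal parabolic subgroup and $N^-$ the opposite unipotent subgroup. Let $\alpha_1,\dots,\alpha_r$ be the simple restricted roots, $\omega_1,\dots,\omega_r\in\fa$ the dual basis, and $\rho$ half the sum of the positive roots with multiplicities. We norm $\fg$ using the Cartan involution. Put
\[
a_j^t=\exp(-t\omega_j),\qquad a(s)=a_1^{s_1}\cdots a_r^{s_r}\quad(s\in\R^r).
\]
For $s_j\geq0$, the maps $g\mapsto a(s)ga(s)^{-1}$ expand $N^-$, and send a compact subset of $P$ into a fixed compact set. Let
\[
\pr_j:N^-\to N_j^-=\exp(\fg_{-\alpha_j}+\fg_{-2\alpha_j})
\]
be the homomorphism that kills the other root spaces.

We normalize Haar measure so that all lattices have covolume at least $3$. For a cocompact lattice $\Gamma$ we write $Y=\Gamma\backslash G$, $V$ for its volume, $m$ for its invariant probability measure and $R$ for the representation on $L^2(Y)$. For $\phi\in C_c(G)$,
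\begin{equation}\label{eq:HS}
\sum_\pi m(\pi,\Gamma)\|\pi(\phi)\|_{\HS}^2=\|R(\phi)\|_{\HS}^2=V\int_Y\sum_{\gamma\in\Gamma_z}\phi*\phi^*(\gamma)\dd m(z).
\end{equation}
Recall that $\Xi(e^Z)\leq C(1+|Z|)^Ce^{-\rho(Z)}$ for dominant $Z\in\fa$. If $\psi\in C_c(G)$ is non-negative and bi-$K$-invariant, and $\reg$ is the regular representation, then
\begin{equation}\label{eq:Xi}
\|\reg(\psi)\|=\int_G\psi\,\Xi,\qquad \psi*\psi^*\leq\|\psi\|_2^2\,\Xi .
\end{equation}

\subsection{Stabilizers}\label{ss:stab}

\begin{lem}\label{lem:sep}
Every non-central $\gamma\in\Gamma_z$ satisfies $\|\Ad\gamma-1\|\geq c(\log V)^{-2}$. Consequently $\Gamma_z$ has at most $C(\log V)^Ce^{Ct}$ elements with $|\gamma|\leq t$.
\end{lem}

\begin{proof}
By Margulis' theorem $\Gamma$ is arithmetic, and the degree $d$ of its field of definition is at most $C\log V$ \cite{BP89}, \cite[\S3]{Bel07}. The element $\gamma$ is semisimple. The eigenvalues of $\Ad\gamma$ are algebraic units of degree at most $Cd$. Each of their Galois conjugates either has modulus one or is again an eigenvalue of $\Ad\gamma$.

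Suppose that $\|\Ad\gamma-1\|<cd^{-2}$. The eigenvalues then have Mahler measure $1+O(cd^{-2})$, so they are roots of unity by Dobrowolski's bound \cite{Do79}. Their orders are at most $Cd^2$, so they equal $1$ if $c$ is small. The second assertion follows by packing.
\end{proof}

For $u\in N^-$, let $X_j(u)$ be the component of $\log u$ in $\fg_{-\alpha_j}$.

\begin{lem}\label{lem:gen}
Fix a compact set $\Omega_P\subset P$. Let $V$ be large and $t\geq\sqrt{\log V}$. For all $z\in Y$ outside a set of measure $e^{-t}$, every non-central $\gamma=up\in\Gamma_z$ with $u\in N^-$, $p\in\Omega_P$ and $|\gamma|\leq t$ satisfies $|X_j(u)|\geq e^{-Ct}$ for all $j$.
\end{lem}

\begin{proof}
Fix $j$. By \cite{Ti71}, $\Ad G$ has an irreducible real representation $E$ whose highest restricted weight $\varpi$ is a multiple of the $j$-th fundamental weight, and whose highest weight space is a line $\R v$. Let $\Pi$ be the projection onto the weight space of $\varpi-\alpha_j$. For $B\in\operatorname{End}(E)$ put $\Phi_B(g)=\Pi(g^{-1}Bgv)$.

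We claim that $\Phi_B=0$ only for scalar $B$. Suppose first that $\Pi(pw)=0$ for all $p\in P$. Then $\Pi$ vanishes on the $P$-module $E'$ generated by $v$ and $w$. If $E'\neq\R v$, take a weight vector in $E'$ whose weight is maximal among those different from $\varpi$. Some simple root space maps it to a non-zero multiple of $v$, so its weight is $\varpi-\alpha_i$. This is a weight of $E$ only for $i=j$, a contradiction. Hence $w\in\R v$. It follows that if $\Phi_B=0$, then every $gv$ is an eigenvector of $B$. As $G$ is connected and $E$ is irreducible, $B$ is scalar.

Let $\mathcal O$ be a compact neighborhood of $e$ in $G$. By the claim and Lemma \ref{lem:sep}, we have $\sup_{\mathcal O}|\Phi_\gamma|\geq c(\log V)^{-2}$ for non-central $\gamma\in\Gamma_z$. The $\Phi_B$ form a finite dimensional space of analytic functions. So by \cite[Proposition 3.4]{KM98},
\[
\vol\{g\in\mathcal O:|\Phi_B(g)|\leq\theta\sup\nolimits_{\mathcal O}|\Phi_B|\}\leq C\theta^c .
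\]
Sum this over the $e^{O(t)}$ non-central elements of $\Gamma_z$ with $|\gamma|\leq t+O(1)$, and integrate over $z$. Since $\Gamma_{zg}=g^{-1}\Gamma_zg$, we find that outside a set of measure $e^{-t}/r$, all non-central $\gamma\in\Gamma_z$ with $|\gamma|\leq t$ satisfy $|\Pi(\gamma v)|\geq e^{-Ct}$. Finally, $\Pi(upv)$ is a bounded multiple of $X_j(u)v$.
\end{proof}

\subsection{Unitary representations}\label{ss:rep}

For a root $\beta$, let $H_\beta$ be the connected rank one subgroup whose Lie algebra is generated by $\fg_{\pm\beta}$.

\begin{lem}\label{lem:temp}
There is a simple root $\beta$ such that every unitary representation of $G$ without non-zero invariant vectors is tempered on $H=H_\beta$.
\end{lem}

\begin{proof}
By the Howe-Moore theorem, such a representation $\pi$ has no non-zero vector fixed by a non-trivial unipotent subgroup. We use two standard facts. Representations induced from amenable subgroups are tempered. So are representations with a dense set of vectors whose coefficients lie in $L^{2+\eps}$ for all $\eps>0$ \cite{CHH88}.

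Suppose that the restricted root system is not of type $B_2$ or $BC_2$. Choose $\beta$ and a root $\beta'$ that form a basis of a closed subsystem of type $A_2$; in type $G_2$, take long roots. Then $\mathfrak z=\fg_{\beta'}+\fg_{\beta+\beta'}$ is abelian, is normalized by $H$, and has no zero weight for $A\cap H$. The stabilizer in $H$ of a non-zero element of $\mathfrak z^*$ therefore contains no split torus, so it is amenable. By Mackey theory, $\pi|_H$ is a direct integral of representations induced from these stabilizers, and is tempered.

In the remaining cases, let $m_1,m_2,m_3$ be the multiplicities of the roots $e_1\pm e_2$, $e_i$ and $2e_i$. They are as follows.
\[
\begin{array}{c|cccccc}
\fg&\mathfrak{so}(n,2)&\mathfrak{sp}_4(\C)&\mathfrak{su}(n,2)&\mathfrak{sp}(n,2)&\mathfrak{so}^*(10)&\mathfrak e_{6(-14)}\\ \hline
m_1&n-2&2&2&4&4&6\\
m_2&0&0&2n-4&4n-8&4&8\\
m_3&1&2&1&3&1&1
\end{array}
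\]
We measure $h\in H$ by the value $t$ of $\beta$ on its Cartan projection. At a symplectic matrix with singular values $e^{\pm t_i}$, $t_i\geq 0$, the Schwartz coefficients of the oscillator representation are $O(\prod_ie^{-t_i/2})$.

For $\mathfrak{so}(n,2)$ with $n\geq4$, take $\beta=2e_2$. Then $H$ normalizes the Heisenberg algebra $\fg_{e_1-e_2}+\fg_{e_1+e_2}+\fg_{2e_1}$. Up to a double cover, $\pi|_H$ is a direct integral of tensor products with an oscillator representation. These have a dense set of coefficients that are $O(e^{-m_1t/4})$. Temperedness requires $e^{-t/2}$, and $m_1\geq2$.

Otherwise take $\beta=e_1-e_2$ and $\mathfrak z=\fg_{2e_1}+\fg_{e_1+e_2}+\fg_{2e_2}$, and apply Mackey theory to $\mathfrak z$. The stabilizer $S<H$ of a non-zero $\psi\in\mathfrak z^*$ is amenable unless, after conjugation, $\psi$ is the pairing with some $W\in\fg_{-e_1-e_2}$. Complete $W$ to an $\mathfrak{sl}_2$-triple. Then $S$ centralizes the triple, so it is reductive. Its positive root has multiplicity $m_1-m_3$, since $\operatorname{ad}W$ maps $\fg_{e_1-e_2}$ onto $\fg_{-2e_2}$. The form $\psi([\cdot,\cdot])$ is non-degenerate on $\fg_{e_1}+\fg_{e_2}$, since $\operatorname{ad}W$ maps $\fg_{e_1}$ onto $\fg_{-e_2}$.

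The inducing representation of $S$ is thus a tensor product with an oscillator representation, and has a dense set of coefficients that are $O(e^{-m_2t/4})$. A compact subset of $S\backslash H$ meets its translate by $h$ in measure $O(e^{-m_3t})$. So the induced representation has a dense set of coefficients that are $O(e^{-(m_3+m_2/4)t})$. Temperedness requires $e^{-m_1t/2}$, and the table gives $m_3+m_2/4\geq m_1/2$ in all these cases.
\end{proof}

We write the irreducible unitary spherical representations as $\pi_\lambda$, with $\lambda\in\fa_\C^*$ and $\re\lambda$ dominant. Then $\re\lambda$ is bounded, and the spherical function satisfies
\begin{equation}\label{eq:sph}
|\varphi_\lambda(g)|\leq e^{|\re\lambda||g|}\,\Xi(g).
\end{equation}
Let $\phi_\theta$ be the uniform probability density on the ball of radius $\theta$ around $e$ in $G$.

\begin{lem}\label{lem:lower}
Fix a small enough $c>0$. If $\Lambda\geq2$, $|\lambda|\leq\Lambda$ and $\theta=c/\Lambda$, then for every dominant $Z\in\fa$,
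\[
\|\pi_\lambda(\phi_\theta*\delta_{e^Z}*\phi_\theta)\|\geq\Lambda^{-C}e^{(\re\lambda-\rho)(Z)}.
\]
\end{lem}

\begin{proof}
Let $I_\lambda$ be the spherical principal series, realized on $L^2(K/M)$. We recall the following from \cite{Ko69} and \cite[Chapters III and VI]{He08}. Since $\re\lambda$ is dominant, the constant function $1$ is cyclic for $I_\lambda$. Unitarity gives a Weyl group element $w$ with $w\lambda=-\bar\lambda$. The standard intertwining operator $\mathcal A:I_\lambda\to I_{w\lambda}$, normalized by $\mathcal A1=1$, is a product of rank one operators whose parameters $\zeta$ have $\re\zeta\geq0$. The eigenvalues of a rank one operator on $K$-types are products of factors $(x-\zeta)/(x+\zeta)$ with $x>0$.

Hence $\mathcal A$ is a contraction of $L^2(K/M)$. The form $\langle\mathcal A\,\cdot,\cdot\rangle$ is invariant under $I_\lambda$. So if $v_0$ is the unit spherical vector of $\pi_\lambda$, the map $I_\lambda(g)1\mapsto\pi_\lambda(g)v_0$ extends to a contraction $\psi\mapsto v_\psi$, and
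\[
\langle\pi_\lambda(g)v_\psi,v_0\rangle=\int_K\psi(k)\,e^{(\lambda-\rho)(\iota(g,k))}\dd k,\qquad\text{where } gk\in K\exp(\iota(g,k))N .
\]
Take for $\psi$ the uniform probability density on the $\theta$-ball around the base point of $K/M$. Conjugation by $e^Z$ does not expand $N^-$. Hence $\iota(g,k)=Z+O(\theta)$ when $k$ is in the support of $\psi$ and $g$ is in the support of $\phi_\theta*\delta_{e^Z}*\phi_\theta$. There the coefficient equals $e^{(\lambda-\rho)(Z)}(1+O(c))$. We conclude since $\|v_\psi\|\leq\|\psi\|_2\leq\Lambda^C$.
\end{proof}

\subsection{The Nevo-Zimmer theorem}\label{ss:NZ}

All actions are on the right. We use the following form of \cite[Theorem 1]{NZ02}. It is also the commutative case of \cite[Theorem C]{BBH23}.

\begin{thm}\label{thm:NZ}
Let $\mathcal X$ be a compact metrizable $G$-space and $\nu_P$ a $P$-invariant probability measure on $\mathcal X$. Assume that the quasi-invariant measure $\nu=\int_K\nu_Pk\dd k$ is $G$-ergodic. Then either $\nu_P$ is $G$-invariant, or there are a proper parabolic subgroup $Q\supset P$ and a Borel map $\Theta:\mathcal X\to Q\backslash G$ such that $\Theta(\xi g)=Qg$ for $\nu_P$-almost every $\xi$ and almost every $g\in G$.
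\end{thm}

\section{Returns of horospheres}\label{sec:returns}

In \S\ref{ss:transport} we introduce returns and a transport inequality for them. In \S\ref{ss:spread} we spread returns from a small set to most of $Y$.

\subsection{Mass transport}\label{ss:transport}

Let $Q\supset P$ be a proper parabolic subgroup and $N_Q^-$ the unipotent radical of the opposite one. Fix a symmetric compact neighborhood $\Omega$ of $e$ in $Q$.

\begin{defn}
A \emph{return} of $z\in Y$ is a pair $(u,q)\in N_Q^-\times Q$ such that $zuq=z$. For a bounded symmetric neighborhood $U$ of $e$ in $N_Q^-$, let $\mathcal R(z;U)$ be the set of returns of $z$ in $U\times\Omega$, and let $F(z;U)\geq1$ be its cardinality.
\end{defn}

If $(u,q)$ and $(u',q')$ are returns of $z$, then
\begin{equation}\label{eq:diff}
(u^{-1}u',\ q'q^{-1})\quad\text{is a return of }zu .
\end{equation}
We say that $U'$ is \emph{$n$-controlled} by $U$ if it is covered by $n$ sets $E$ with $E^{-1}E\subset U$.

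\begin{lem}\label{lem:transport}
If $U'$ is $n$-controlled by $U$, then for every Borel function $\psi\geq0$ on $Y$,
\[
\int_Y\frac1{F(z;U)}\sum_{(u,q)\in\mathcal R(z;U')}\psi(zu)\dd m(z)\leq Cn\int_Y\psi\dd m .
\]
\end{lem}

\begin{proof}
Measure the set of all triples $(z,u,q)$ with $zuq=z$ by $m$ times counting measure. The map $(z,u,q)\mapsto(zu,u^{-1},q^{-1})$ is an involution of this set, and it preserves the $N_Q^-$-orbit of the base point.

To compute its Jacobian, take $v\in N_Q^-$ near $e$ and write $qv=v'q'$ with $v'\in N_Q^-$ and $q'\in Q$. Then $(v^{-1}uv',q')$ is a return of $zv$, and its image has base point $zuv'$. So the Jacobian is that of $v\mapsto v'$ at $e$, which is the absolute value of the determinant of $\Ad q$ on $\fg/\mathfrak q$. This is bounded above and below on $\Omega$. The left side is therefore at most
\[
C\int_Y\psi(z)\sum_{(u,q)\in\mathcal R(z;U')}\frac1{F(zu;U)}\dd m(z).
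\]
Partition $U'\times\Omega$ into at most $Cn$ sets on which $u^{-1}u'\in U$ and $q'q^{-1}\in\Omega$. If one of them contains $k$ returns of $z$, then each of these has $F(zu;U)\geq k$ by \eqref{eq:diff}. So the inner sum is at most $Cn$.
\end{proof}

\subsection{From the mean to typical points}\label{ss:spread}

Let $\beta$ and $H$ be given by Lemma \ref{lem:temp}. From now on $Q=LN_Q$ is the standard parabolic subgroup whose Levi subgroup has $\beta$ as its only simple root. Put
\[
b=\sum_{\alpha_j\neq\beta}\omega_j,\qquad a^t=\exp(-tb).
\]
Then $b\neq0$, and $a^t$ centralizes $L\supset H$.

Fix a symmetric compact neighborhood $\Omega_P$ of $e$ in $P$ that contains no non-trivial central element. Choose $\Omega\subset Q$ so small that $\Omega\subset(N^-\cap L)\Omega_P$. Let $U$ be the exponential of the open unit ball in the Lie algebra of $N_Q^-$, and set
\[
U_t=a^tUa^{-t},\qquad F_t(z)=F(z;U_t).
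\]
The function $F_t$ increases with $t$. The set $U_t$ is $C$-controlled by itself, uniformly in $t$.

\begin{prop}\label{prop:spread}
Let $t\geq0$, $M_0\geq D\geq2$ and $\eta>0$. Assume that $\tau=m\{F_t\geq M_0\}>0$. Then
\[
m\Big\{F_{t+C\log D}<\frac{c\,\eta M_0}{D}\Big\}\leq2\eta+\frac{C\log D}{\sqrt{\tau D}} .
\]
\end{prop}

\begin{proof}
Let $K_H=K\cap H$. Choose $h_0\in A\cap H$ such that the product of the eigenvalues greater than $1$ of $\Ad h_0$ on the Lie algebra of $H$ equals $D$. Let $\mu$ be the bi-$K_H$-invariant probability measure on $K_Hh_0K_H$. By Lemma \ref{lem:temp} and the bound on the Harish-Chandra function of $H$,
\begin{equation}\label{eq:ram}
\|R(\mu)|_{L^2_0(Y)}\|\leq CD^{-1/2}\log D .
\end{equation}

Put $\ell=C_1\log D$ with $C_1$ large, and let $h$ be in the support of $\mu$. Conjugation by $h$ distorts $N_Q$ and $N_Q^-$ by at most $D^C$. Hence
\[
a^\ell h^{-1}\,U_t^{-1}U_t\,ha^{-\ell}\subset U_{t+2\ell}.
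\]
Moreover, $\Omega$ can be partitioned into at most $C_2D$ pieces such that
\[
a^\ell h^{-1}\,q'q^{-1}\,ha^{-\ell}\in\Omega\qquad\text{whenever $q$ and $q'$ lie in the same piece.}
\]
Indeed, the $N_Q$-component is made small by $a^\ell$. For the $L$-component, $\Ad h$ is trivial on the ideal complementary to the Lie algebra of $H$. So a small neighborhood of $e$ in $L$ meets its conjugate by $h$ in measure at least $c/D$, and the partition is obtained by packing.

Let $\mathcal B$ be the set of $z$ with $F_{t+2\ell}(za^{-\ell})<\eta M_0/(C_2D)$. We must bound $m(\mathcal B)$.

Suppose that $F_t(z)\geq M_0$, and sort the returns in $\mathcal R(z;U_t)$ by the piece containing $q$. At most $\eta F_t(z)$ of them lie in pieces that hold fewer than $\eta F_t(z)/(C_2D)$ returns. For any other return $(u,q)$, apply \eqref{eq:diff} to the returns in its piece and conjugate by $ha^{-\ell}$. This shows that $zuh\notin\mathcal B$.

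Now average over $h$. For at least half of the returns in $\mathcal R(z;U_t)$, the point $zu$ belongs to
\[
W=\big\{z'\in Y:\ \mu\{h:z'h\in\mathcal B\}\leq2\eta\big\}.
\]
Lemma \ref{lem:transport} with $\psi=1_W$ gives $m(W)\geq c\tau$. By \eqref{eq:ram},
\[
2\eta\,m(W)\geq\langle R(\mu)1_{\mathcal B},1_W\rangle\geq m(\mathcal B)m(W)-CD^{-1/2}(\log D)\sqrt{m(W)} .
\]
Dividing by $m(W)$ finishes the proof.
\end{proof}

\section{Typical points have few returns}\label{sec:typical}

In \S\ref{ss:coupling} we turn Theorem \ref{thm:NZ} into a statement about couplings on quotients of large volume. In \S\ref{ss:few} we build such couplings from returns.

\subsection{Couplings}\label{ss:coupling}

Let $\chi$ be the probability density on $G$ proportional to $e^{-C_0|g|}$, with $C_0$ so large that $\sqrt\chi$ is integrable. For $y\in Y$, let $f_y$ be the density with respect to $m$ of the point $yg$, where $g$ has law $\chi$. Then
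\begin{equation}\label{eq:harnack}
|\log f_y(zg)-\log f_y(z)|\leq C_0|g|,\qquad\int_Yf_y(z)\dd m(y)=1 .
\end{equation}

\begin{prop}\label{prop:coupling}
There is $C_3$ with the following property. Let $\kappa>0$, let $\cK\subset N^-$ be compact, and let $\cK_1,\dots,\cK_r\subset\cK$ be compact sets with $e\notin\pr_j(\cK_j)$. Let $T$ be large in terms of these data, and suppose that $\sigma\geq2T$ and $V\geq e^{C_3\sigma}$.

Fix $y\in Y$ and put $x=z\,a(s)$, where $z$ has law $f_ym$ and $s$ is independent and uniform in $[\sigma-T,\sigma+T]^r$. Let $w_1,\dots,w_r$ be random elements of $\cK$ such that the law of each $xw_j$ is at most $\kappa^{-1}$ times the law of $x$. Then
\[
\mathbb P(w_j\in\cK_j\text{ for all }j)<\kappa .
\]
\end{prop}

\begin{proof}
Assume that there is a sequence of counterexamples with $T\to\infty$. We omit its index from the notation.

The law of $x$ is asymptotically invariant in total variation under each element of $P$. For $A$, this holds because the cubes are F\o lner sets. For $M$, it holds because $f_y$ is $K$-invariant. For $n\in N$, it follows from \eqref{eq:harnack}, since $a(s)na(s)^{-1}\to e$ uniformly on the cube.

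Let $f$ be the density of $xk$, with $k$ uniform in $K$. Bi-$K$-invariant measures commute under convolution. So $f$ comes from a density $\varsigma*\chi$ on $G$, where $\varsigma$ is a probability measure supported in $\{|g|\leq C\sigma\}$. Hence $f$ satisfies the Lipschitz bound in \eqref{eq:harnack}, and
\begin{equation}\label{eq:small}
\int_Y\sqrt f\dd m\leq V^{-1/2}\int_G\sqrt{\varsigma*\chi}\leq V^{-1/2}e^{C\sigma}\longrightarrow0
\end{equation}
if $C_3$ is large.

Let $\mathcal X$ be the compact space of $C_0$-Lipschitz functions $\xi$ on $G/K$ that vanish at the base point. The group acts by $(\xi h)(g)=\xi(hg)-\xi(h)$. The map
\[
\Delta:Y\to\mathcal X,\qquad\Delta(z)(g)=\log f(zg)-\log f(z),
\]
is equivariant. Along a subsequence, $(\Delta(x),w_1,\dots,w_r)$ converges in law to some $(\xi,w_1,\dots,w_r)$. The law $\nu_P$ of $\xi$ is $P$-invariant, and $\Delta_*(fm)$ converges to $\nu=\int_K\nu_Pk\dd k$. The law of $\xi w_j$ is at most $\kappa^{-1}\nu_P$, and
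\begin{equation}\label{eq:all}
\mathbb P(\pr_j(w_j)\neq e\text{ for all }j)\geq\kappa .
\end{equation}

{\bf Claim.} If $\mathcal X_0\subset\mathcal X$ is an invariant Borel set on which $\nu$ is $G$-invariant, then $\nu(\mathcal X_0)=0$.

By property (T), there is a symmetric compactly supported probability measure $\mu$ on $G$ whose norm is at most $1/2$ in every unitary representation without invariant vectors. For a continuous function $\psi\geq0$ on $\mathcal X$, put $\zeta=(\psi\circ\Delta)\sqrt f$. Then $\langle R(\mu)\zeta,\zeta\rangle\leq\frac12\|\zeta\|_2^2+(\int\zeta\dd m)^2$. By \eqref{eq:small}, we obtain in the limit
\[
\iint\psi(\xi)\psi(\xi h)\,e^{\xi(h)/2}\dd\mu(h)\dd\nu(\xi)\leq\frac12\int\psi^2\dd\nu .
\]
As $\nu$ is quasi-invariant, this extends to bounded Borel functions $\psi\geq0$. Take $\psi=1_{\mathcal X_0}$. The involution $(\xi,h)\mapsto(\xi h,h^{-1})$ preserves $\nu|_{\mathcal X_0}\otimes\mu$ and changes the sign of $\xi(h)$. So the left side equals the integral of $\cosh(\xi(h)/2)$ over $\mathcal X_0\times G$, which is at least $\nu(\mathcal X_0)$. The claim follows.

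Take a $G$-invariant Borel map $\mathrm e$ on $\mathcal X$ that gives the ergodic decomposition of $\nu$ \cite{GS00}, and disintegrate $\nu_P=\int\nu_P^\omega$ over it. Almost every $\nu_P^\omega$ is $P$-invariant and has an ergodic $K$-average. By the claim, almost none of them is $G$-invariant.

Condition on $\mathrm e(\xi)=\omega$. Since $\mathrm e(\xi w_j)=\mathrm e(\xi)$, the conditional law of $\xi w_j$ is at most $\kappa^{-1}\nu_P^\omega$. Apply Theorem \ref{thm:NZ} to $\nu_P^\omega$, and call its parabolic subgroup $Q_\omega$ and its map $\Theta$. Both $\xi$ and $\xi w_j$ are almost surely typical for $\nu_P^\omega$, so for almost every $g$,
\[
Q_\omega w_jg=\Theta(\xi w_jg)=Q_\omega g .
\]
Thus $w_j\in Q_\omega$ almost surely, for every $j$. As $Q_\omega$ is proper, some $\pr_j$ is trivial on $Q_\omega\cap N^-$. This contradicts \eqref{eq:all}.
\end{proof}

\subsection{Constructing the couplings}\label{ss:few}

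\begin{prop}\label{prop:few}
There is $c_1>0$ such that for every $\delta>0$, if $V$ is large in terms of $\delta$ and $t=c_1\log V$, then
\[
m\{F_t<V^\delta\}>\frac1{4r}.
\]
\end{prop}

\begin{proof}
Suppose not. We will choose $T'$, $T$ and $\sigma$, in this order, as large constant multiples of $t$. These multiples depend only on $G$. We then choose $c_1$ so that $V\geq e^{C_3\sigma}$.

\emph{Counting returns by scale.} We use returns for the parabolic subgroup $P$, with the neighborhood $\Omega_P$. Let $U'\subset N^-$ be the exponential of the open unit ball, conjugated by $a(T',\dots,T')$. Let $B_j\subset N_j^-$ be the exponential of the open unit ball. For $s\in\R$ put
\[
U_j(s)=U'\cap\pr_j^{-1}(a_j^sB_ja_j^{-s}),\qquad n_j(s,z)=F(z;U_j(s)).
\]
The set $U_j(s)$ is $C$-controlled by $U_j(s-1)$, uniformly in all parameters.

A return $(u,q)$ counted by $F_t(z)$ can be rewritten as $(uu_L,p)$, where $q=u_Lp$ with $u_L\in N^-\cap L$ bounded and $p\in\Omega_P$. So for suitable $T'$ and $T$ we have $n_j(T-1,z)\geq F_t(z)$ for all $j$. By Lemma \ref{lem:gen}, after increasing $T$, we also have $n_j(-T,z)=1$ outside a set of measure $o(1)$.

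Write $z_j=za_j^\sigma$ and
\[
\varrho_j(s,z)=\frac{n_j(s,z_j)}{n_j(s-1,z_j)}\geq1 .
\]
Lemma \ref{lem:transport} with $\psi=1$ gives $\int\varrho_j(s,z)\dd m(z)\leq C$. Let $\operatorname{av}$ denote the average over $s\in[-T,T]$. Each $z_j$ has law $m$ when $z$ does. Hence there is a set $\mathcal G\subset Y$ of measure at least $1/2$ on which, for all $j$,
\[
n_j(T-1,z_j)\geq V^\delta,\qquad n_j(-T,z_j)=1,\qquad\operatorname{av}\varrho_j\leq C .
\]
By telescoping, $\operatorname{av}\log\varrho_j\geq\delta\log V/(2T)\geq c\delta$ on $\mathcal G$. For $\varrho\geq1$ we have $(\log\varrho)^2\leq\varrho(1-1/\varrho)$. So the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:pos}
\operatorname{av}(1-1/\varrho_j)\geq c\delta^2\qquad\text{on }\mathcal G .
\end{equation}

\emph{The couplings.} By \eqref{eq:harnack}, there is $y\in Y$ with $\int_{\mathcal G}f_y\dd m\geq1/2$. Let $z$ have law $f_ym$, let $s_1,\dots,s_r$ be independent and uniform in $[-T,T]$, and put
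\[
a=a(\sigma+s_1,\dots,\sigma+s_r),\qquad x=za .
\]
Given these, choose $(u_j,p_j)$ uniformly in $\mathcal R(z_j;U_j(s_j))$, independently for each $j$. Set
\[
z_j'=z_ju_ja_j^{-\sigma},\qquad w_j=a^{-1}a_j^\sigma\,u_j\,a_j^{-\sigma}a,\qquad\text{so that}\quad xw_j=z_j'a .
\]
We check the hypotheses of Proposition \ref{prop:coupling}.

First, $\pr_j(w_j)=a_j^{-s_j}\pr_j(u_j)a_j^{s_j}$ lies in $B_j$. Every root that is not a multiple of $\alpha_j$ involves another simple root. So the other components of $\log w_j$ have size at most $e^{CT-\sigma}$, which is at most $1$ if $\sigma/T$ is large. Hence $w_j$ lies in a fixed compact set $\cK$.

Next, $z_j'=z\,a_j^\sigma p_j^{-1}a_j^{-\sigma}$ is at bounded distance from $z$, so $f_y(z)\leq Cf_y(z_j')$. For fixed $s$ and a Borel function $\psi\geq0$, Lemma \ref{lem:transport} gives
\[
\mathbb E\,\psi(z_j')\leq C\int_Y\frac1{n_j(s_j,z_j)}\sum_{(u,p)\in\mathcal R(z_j;U_j(s_j))}(f_y\psi)(z_jua_j^{-\sigma})\dd m(z)\leq C\int_Yf_y\psi\dd m .
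\]
Thus the law of $xw_j$ is at most $C$ times the law of $x$.

Finally, let $\cK_j=\{w\in\cK:\pr_j(w)\notin a_j^{-1}B_ja_j\}$. Given $z$ and $s$, we have $w_j\in\cK_j$ with probability $1-1/\varrho_j(s_j,z)$. The $s_j$ are independent, so \eqref{eq:pos} yields
\[
\mathbb P(w_j\in\cK_j\text{ for all }j)=\mathbb E\prod_j\operatorname{av}(1-1/\varrho_j)\geq\tfrac12(c\delta^2)^r .
\]
For large $V$ this contradicts Proposition \ref{prop:coupling}.
\end{proof}

\section{Proofs of the main theorems}

We prove Theorem \ref{thm:C} in \S\ref{ss:count}, and Theorems \ref{thm:A} and \ref{thm:B} in \S\ref{ss:mult}. When $V$ is bounded, all the sums below are bounded by Lemma \ref{lem:sep} and \eqref{eq:HS}. So we may assume that $V$ is large.

\subsection{Counting}\label{ss:count}

\begin{prop}\label{prop:mean}
There is $c_2>0$ such that for $t=c_2\log V$ and every $\delta>0$,
\[
\int_YF_t\dd m\leq C_\delta V^\delta .
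\]
\end{prop}

\begin{proof}
Suppose that $V$ is large and the integral exceeds $V^\delta$. We have $F_t\leq e^{Ct}$ by Lemma \ref{lem:sep}, and $\int F_t\dd m=\sum_{k\geq1}m\{F_t\geq k\}$. So there is $M_0\leq e^{Ct}$ such that $\tau=m\{F_t\geq M_0\}$ satisfies $M_0\tau\geq V^{3\delta/4}$.

Apply Proposition \ref{prop:spread} with $D=M_0V^{-\delta/4}$ and $\eta=1/(16r)$. Then $\tau D\geq V^{\delta/2}$ and $\log D\leq Ct$. We obtain
\[
m\{F_{Ct}<V^{\delta/5}\}\leq\frac1{8r}+o(1),
\]
where $C$ does not depend on $\delta$. If $Cc_2\leq c_1$, this contradicts Proposition \ref{prop:few}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $t=c_2\log V$, $\Lambda\geq2$ and $\theta=c/\Lambda$. Consider the probability density $\phi=\phi_\theta*\delta_{a^t}*\phi_\theta$. It satisfies $\|\phi\|_\infty\leq\Lambda^Ce^{-2t\rho(b)}$.

Let $\mathcal O$ be the support of $\phi_\theta$. Suppose that $g=g_1a^tg_2$ with $g_i\in\mathcal O$, and that $\gamma g$ lies in the support of $\phi$. Then
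\[
g_1^{-1}\gamma g_1\in\mathcal O^2\,a^t\mathcal O^2a^{-t}\subset\Omega\,U_t,
\]
provided $c$ is small. To see the inclusion, write elements near $e$ in the form $qu$ with $q\in Q$ and $u\in N_Q^-$, and note that conjugation by $a^t$ does not expand $Q$. The inverse of $g_1^{-1}\gamma g_1$ lies in $U_t\Omega$. So at most $F_t(zg_1)$ elements $\gamma\in\Gamma_z$ have this property. By \eqref{eq:HS} and Proposition \ref{prop:mean},
\[
\|R(\phi)\|_{\HS}^2\leq V\|\phi\|_\infty\int_YF_t\dd m\leq C_\delta\Lambda^CV^{1+\delta}e^{-2t\rho(b)} .
\]

Apply Lemma \ref{lem:lower} to $\phi^*$, with $Z=tb$. Since $G$ is simple and $b$ is non-zero and dominant, we have $\re\lambda(b)\geq c|\re\lambda|$. Therefore, for some $c_3>0$ depending only on $G$,
\begin{equation}\label{eq:dens}
\sum_{|\lambda|\leq\Lambda}m(\pi_\lambda,\Gamma)\,V^{c_3|\re\lambda|}\leq C_\delta\Lambda^CV^{1+\delta}.
\end{equation}

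Take $\alpha_0=c_3$. Let $\psi_0\in C_c^\infty(G)$ be a bi-$K$-invariant probability density supported in $\{|g|\leq1\}$. Let $\psi_1$ be the restriction of $\Xi$ to $\{|g|\leq\alpha_0\log V+2\}$, and put $\psi=\psi_0*\psi_1*\psi_0$. Then $\psi\geq0$ everywhere, and $\psi\geq c\,\Xi$ on $\{|g|\leq\alpha_0\log V\}$.

The integral of $\Xi^2$ over a ball is polynomial in the radius, and the spherical transform of $\psi_0$ decays rapidly. So by \eqref{eq:sph}, for every $k$,
\[
|\widehat\psi(\lambda)|\leq C_k(1+|\lambda|)^{-k}(\log V)^CV^{\alpha_0|\re\lambda|}.
\]
Sum \eqref{eq:dens} over dyadic values of $\Lambda$. The trace formula gives
\[
V\int_Y\sum_{\gamma\in\Gamma_z}\psi(\gamma)\dd m(z)=\sum_\lambda m(\pi_\lambda,\Gamma)\widehat\psi(\lambda)\leq C_\delta(\log V)^CV^{1+\delta}.
\]
As $\delta$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Multiplicities and Betti numbers}\label{ss:mult}

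\begin{proof}[Proof of Theorem \ref{thm:A}]
By compactness, it suffices to prove the bound on a neighborhood of a given $\pi$ with $p(\pi)>p$. Choose $p<p_1<p_2<p(\pi)$ and a small $\eps>0$.

Some $K$-finite coefficient $\langle\pi(g)v,v'\rangle$, with unit vectors $v$ and $v'$, is not $O(e^{-2\rho(Z)/p_2})$ for $g\in Ke^ZK$ and $Z$ dominant. So we may choose $g$, with $J=e^{2\rho(Z)}$ as large as we wish, such that
\[
|\langle\pi(g)v,v'\rangle|>J^{-1/p_1}.
\]
By admissibility, there are $f,f'\in C_c(G)$, independent of $g$, with $\pi(f)v=v$ and $\pi(f')v'=v'$. Put $\phi_0=f'^**\delta_g*f$. The set
\[
\mathcal U=\{\pi':\|\pi'(\phi_0)\|>J^{-1/p_1}\}
\]
contains $\pi$, and is open because the norm is lower semicontinuous on the unitary dual.

Let $\psi_0$ be a fixed non-negative bi-$K$-invariant function in $C_c(G)$ that dominates $|f|$ and $|f'^*|$. Then $|\phi_0|\leq\psi:=\psi_0*\delta_g*\psi_0$. If $J$ is large enough, \eqref{eq:Xi} gives $\|\reg(\psi)\|\leq J^{-(1-\eps)/2}$. Also $\psi$ is then supported in $\{|h|\leq C_4\log J\}$, where $C_4$ depends only on $G$. We now fix $g$.

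Put
\[
\alpha=\frac{\alpha_0}{2C_4},\qquad n=\Big\lfloor\frac{\alpha\log V}{2\log J}\Big\rfloor,\qquad\phi=(\phi_0^**\phi_0)^{*n},\qquad\psi_n=(\psi^**\psi)^{*n}.
\]
Then $|\phi|\leq\psi_n$ and $\|\psi_n\|_2^2\leq C_\pi J^{-2n(1-\eps)}$. The function $\psi_n*\psi_n^*$ is supported in $\{|h|\leq\alpha_0\log V\}$. By \eqref{eq:HS}, \eqref{eq:Xi} and Theorem \ref{thm:C},
\[
J^{-4n/p_1}\sum_{\pi'\in\mathcal U}m(\pi',\Gamma)\leq\|R(\phi)\|_{\HS}^2\leq C_{\pi,\eps}V^{1+\eps}J^{-2n(1-\eps)} .
\]
Since $J^{2n}$ is comparable to $V^\alpha$, the sum is $O(V^{1+\eps-\alpha(1-\eps-2/p_1)})$. For small $\eps$, this exponent is less than $1-\alpha(1-2/p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Matsushima's formula,
\[
b_i(\mathcal M)=\sum_\pi m(\pi,\Gamma)\dim H^i(\fg,K;\pi),
\]
and only finitely many $\pi$ have non-zero cohomology. A tempered one has cohomology only in degrees with $|2i-\dim X|\leq\delta(G)$ \cite[Theorem III.5.1]{BW00}. In the other degrees, every $\pi$ that contributes has $p(\pi)>2$, and Theorem \ref{thm:A} applies to each of them. If $\delta(G)=0$, this covers all degrees but the middle one. The last assertion then follows by computing the Euler characteristic.
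\end{proof}

\end{document}
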